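\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{aliascnt}

\newtheorem{thm}{Theorem}[section]
\newcommand{\thmautorefname}{Theorem}
\numberwithin{equation}{thm}
\newaliascnt{prop}{thm}
\newtheorem{prop}[prop]{Proposition}
\aliascntresetthe{prop}
\newcommand{\propautorefname}{Proposition}
\newaliascnt{lem}{thm}
\newtheorem{lem}[lem]{Lemma}
\aliascntresetthe{lem}
\newcommand{\lemautorefname}{Lemma}
\newaliascnt{crl}{thm}
\newtheorem{crl}[crl]{Corollary}
\aliascntresetthe{crl}
\newcommand{\crlautorefname}{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\newcommand{\Aff}{\mathbb{A}^1}
\newcommand{\Proj}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
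\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{A stable Riemann existence theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Riemann existence theorem for tame Galois covers with many branch points in characteristic $p$, with no restriction on the order of the group. Once every branch class is repeated often enough, a component of the complex Hurwitz space contains a cover with good tame reduction if and only if its lifting invariant has order prime to $p$. We also show that, on any curve, arbitrary wild local extensions can be prescribed at finitely many points while all other ramification is tame and lies in given generating classes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a finite group. By Riemann's existence theorem, the connected $G$-covers of the complex projective line are described by the \emph{Nielsen tuples} $(g_1,\dots,g_n)$, which generate $G$ and have product $1$. Grothendieck \cite{SGA1} showed that a tame $G$-cover in characteristic $p$ lifts to characteristic $0$, and so has a Nielsen tuple as well. We say that the tuples obtained in this way \emph{occur in characteristic $p$}. This property depends only on the braid orbit of the tuple, that is, on a component of the Hurwitz space. If $p\nmid|G|$, then every tuple occurs. If $p$ divides $|G|$, it is not known which tuples occur; this is part of the open problem of describing the tame fundamental group \cite[Section 2.2]{HOPS}. The proof of Abhyankar's conjecture by Raynaud \cite{Ray94} and Harbater \cite{Har} identifies the Galois groups over an affine curve, but the covers it produces are wild.

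Covers with prescribed local monodromy and group of order divisible by $p$ have mostly been found for special groups or special ramification. Katz and Tiep \cite{KT} and Lee \cite{Lee} studied which finite groups and local monodromies come from hypergeometric sheaves on $\Gm$. For tame covers there are criteria for three branch points and cyclic Sylow $p$-subgroups \cite{Ray99,Obu17}, and results on symmetric and alternating groups and on tame maps to the line \cite{BW,Oss,SY}. Patching \cite{HS} assembles tame covers from subgroups of order prime to $p$, but these subgroups can be too few. For example, when $p=2$ they cannot give an $\mathsf A_5$-cover whose branch cycles are one $5$-cycle and some $3$-cycles. Over $\mathbb C$ there is a uniform answer when the branch points are numerous: by a theorem going back to Conway and Parker \cite{FV,Woo}, the braid orbits are then classified by a lifting invariant.

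In this paper we solve the problem in characteristic $p$ in this stable range, for every $G$. Fix conjugacy classes $K_1,\dots,K_m$ of elements of order prime to $p$ which together generate $G$. Our main result, \autoref{mainthm}, says that \emph{a Nielsen tuple from these classes, with sufficiently many entries in each, occurs in characteristic $p$ if and only if $\tilde g_1\cdots\tilde g_n=1$ in every central extension of $G$ by a finite $p$-group}, where $\tilde g_i$ is the lift of $g_i$ of order prime to $p$. For instance, the Nielsen tuples of $n$ three-cycles in $\mathsf A_d$ form two orbits when $n\geq d\geq5$ \cite{Fri}. For large $n$, both occur when $p\geq 5$ and exactly one occurs when $p=2$. The theorem also treats an arbitrary base curve with arbitrary local extensions prescribed at finitely many points. There the only condition on large numbers of further branch points in the classes $K_i$ is the one imposed by $G^{\mathrm{ab}}$. We do not make the bounds explicit, and we do not count the components of the Hurwitz space in characteristic $p$.

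The proof passes through wild covers. The essential ones have all slopes at $\infty$ less than $1$, as do hypergeometric sheaves whose wild part has dimension at least $2$. In \autoref{sylow} we show that every strongly closed subgroup which is not Sylow gives rise to a relative version of such a cover. In \autoref{absorber} we use its pullbacks by polynomials, together with Alperin's fusion theorem, to cancel wild monodromy. This leads to \autoref{fill}: every torsor on the boundary of a nonarchimedean disc extends over the disc with tame branching in the given classes. The use of tails of semistable reductions and of Runge approximation for $p$-groups comes from Raynaud \cite{Ray94}, and patching over a Sylow normalizer from Harbater \cite{Har} and Pop \cite{Pop}. Tails of small slope appear in \cite{Ray99,Obu13}, and pullbacks are used to reduce wild inertia in \cite{Kum}. The classification of finite simple groups is not used.

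\section{Preliminaries}\label{prelim}

Let $k$ be an algebraically closed field of characteristic $p$. Let $\Omega_p$ and $\Omega_0$ be the completed algebraic closures of $k((t))$ and of the fraction field of the Witt ring of $k$. We write $\Omega$ for either field. We fix an isomorphism between $\mathbb C$ and $\mathbb C_p\subseteq\Omega_0$. It gives compatible roots of unity of order prime to $p$ in $\Omega_0$, $k$ and $\Omega_p$.

Throughout, $G$ is a finite group, $\N(Q)=\N_G(Q)$, and $K\subseteq G$ is a conjugation-invariant set of $p'$-elements. Torsors are finite \'etale and need not be connected. We identify them with conjugacy classes of homomorphisms from the fundamental group, and call the image the \emph{monodromy group}.

Analytic spaces are taken in the sense of \cite{Ber}. Let $\zeta(a,r)$ be the boundary point of the disc $|x-a|\leq r$. If $r\notin|\Omega^\times|$, we call $\zeta=\zeta(a,r)$ a \emph{circle} about $a$. Its completed residue field $\HH(\zeta)$ consists of the series $\sum_{i\in\mathbb Z}c_i(x-a)^i$ with $|c_i|r^i\to0$ as $|i|\to\infty$. We write $\pi(\zeta)$ for the absolute Galois group of this field. A \emph{region} $W$ is a closed disc over $\Omega_p$ minus finitely many smaller open discs with disjoint closures, all the boundary points being circles. We write $\pi(W)$ for the group classifying its finite \'etale covers.

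The group $\pi(\zeta)$ is an extension of $\prod_{\ell\neq p}\mathbb Z_\ell$ by a pro-$p$ group. So are the inertia groups $I(a)$ and $I(\infty)$ at points of the line over $k$ or $\Omega$. The quotient has a generator $\gamma$ which multiplies each $(x-a)^{1/n}$ by the chosen root of unity. At $\infty$ we use $x^{1/n}$, and on an abstract curve we use a local parameter. Over $k$, we write $P(\infty)$ for the wild inertia group and $I(\infty)^u$ for the upper ramification groups.

\begin{dfn}
A \emph{type} is a pair $(Q,c)$, where $Q\leq G$ is a $p$-subgroup, $c\in \N(Q)$, and $cQ$ has order prime to $p$. A homomorphism from one of the groups above \emph{has type $(Q,c)$} if it maps the pro-$p$ subgroup into $Q$ and the lifts of $\gamma$ into $cQ$. We abbreviate $(1,c)$ to $c$.
\begin{enumerate}[label=(\roman*)]
\item A \emph{$K$-cover} of a curve or region is a $G$-torsor on the complement of finitely many rational points, near each of which it is a Kummer torsor with type in $K$.
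\item A type is \emph{realizable} if some $K$-cover of $\Aff_k$ has this type at $\infty$.
\item A homomorphism $\pi(\zeta)\to G$, for a circle $\zeta$ over $\Omega_p$, is \emph{fillable} if it extends to a $K$-cover of the closed disc bounded by $\zeta$.
\end{enumerate}
\end{dfn}

Thus the Kummer torsor of type $c$ on $\Gm$ has type $c$ at both $0$ and $\infty$. In particular, every element of $K$ is realizable. We will use the following known facts.

\begin{enumerate}[label=(F\arabic*)]
\item If $g_1\cdots g_n=g$ and $a_1,\dots,a_n\in\mathbb C_p$ are distinct, there is a torsor on $\Aff_{\Omega_0}\setminus\{a_i\}$ with branch cycles $g_i$ at $a_i$ and $g$ at $\infty$. A tame cover over $k$ lifts uniquely to $\Omega_0$ once its branch points are lifted, and the types are preserved. For a group of order prime to $p$, every Nielsen tuple occurs \cite[XIII]{SGA1}.

\item Every finite group generated by $p$-elements is the monodromy group of a torsor on $\Aff_k$ \cite{Ray94}. After a Kummer pullback, the inertia group at $\infty$ is a $p$-group.

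\item A torsor on $\Aff_k$ on which $I(\infty)^1$ acts trivially is trivial. Indeed, by the Euler--Poincar\'e formula, a nontrivial irreducible representation of $\pi_1(\Aff_k)$ has Swan conductor at least its dimension.

\item The fundamental group of a connected affine $\mathbb F_p$-scheme has $p$-cohomological dimension at most $1$. So homomorphisms from it lift along surjections whose kernel is a $p$-group. This applies to $\pi(W)$ and, over $\Omega_p$, to $\pi(\zeta)$. For a local system $V$ of $\mathbb F_p$-spaces, $H^1(V)$ is the cokernel of $\mathrm{Frob}-1$ on the sections of the vector bundle $\VV=V\otimes\OO$. Over $\HH(\zeta)$, the image of $\mathrm{Frob}-1$ is open.

\item Torsors on a circle or region, and isomorphisms between them, extend to a neighborhood \cite[Section 3.4]{Ber}. Hence torsors can be glued along a circle on which they are isomorphic.

\item A torsor over $k((1/x))$ defines a \emph{constant} torsor on $\{|x|>1\}$ over $\Omega_p$, with the same monodromy group and type on each circle about $0$. The same holds for $k((x-a))$ and $\{0<|x-a|<1\}$. By rescaling, a realizable type is the type of a fillable homomorphism on arbitrarily small circles about any point.

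\item Let $C$ be a smooth projective curve over $k$. A finite analytic cover of $C_{\Omega_p}$ is algebraic, so it is defined over a finitely generated $k$-algebra. A general specialization to $k$ preserves the monodromy group, the branch points in $C(k)$, the number of branch points, and their types and ramification groups. If the completion at a point of $C(k)$ comes from $k$, it is preserved too, since by Krasner's lemma it is determined by a finite jet.
\end{enumerate}

\begin{dfn}
A conjugation-invariant set $X$ of $p$-elements of $G$ is \emph{strongly closed} if $X\cap Q$ is a subgroup for every $p$-subgroup $Q$. A subgroup contained in $X$ is an \emph{$X$-subgroup}. A torsor on an open subset of $\Aff_k$ is \emph{$X$-small} if the image of $I(\infty)^1$ is contained in $X$ and the image of $P(\infty)$ is not. For a torsor under a subquotient of $G$, we apply this to the preimages of these images.
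\end{dfn}

The maximal $X$-subgroups of a subgroup $H$ are the intersections of $X$ with the Sylow $p$-subgroups of $H$. They are conjugate under $\langle X\cap H\rangle$. So if $T$ is one of them, the Frattini argument gives $H=\langle X\cap H\rangle\N_H(T)$.

\section{Lifting torsors through $p$-groups}

In this section $\Omega=\Omega_p$. We first attach discs to a torsor which is only given modulo a $p$-group.

\begin{lem}\label{assembly}
Let $Q\leq G$ be a $p$-subgroup and let $Z$ be an $\N(Q)/Q$-torsor on $\Aff_k\setminus\Sigma$. Suppose that for each $a\in\Sigma$, the restriction of $Z$ to some circle $\zeta_a$ about $a$ of radius less than $1$ lifts to a fillable homomorphism $\beta_a:\pi(\zeta_a)\to\N(Q)$. This holds if $Z$ has type $cQ$ at $a$ and $(Q,c)$ is realizable. Then there is a $K$-cover of $\Aff_k$ whose local monodromy at $\infty$ takes values in $\N(Q)$ and has, modulo $Q$, the same type and upper ramification groups as $Z$.
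\end{lem}

\begin{proof}
Let $U=\Aff_\Omega\setminus\Sigma$. By Runge's theorem, $\OO(U)$ is dense in $\bigoplus_a\HH(\zeta_a)$. By (F4), the map $H^1(U,V)\to\bigoplus_aH^1(\zeta_a,V)$ is therefore surjective for every $\mathbb F_p$-local system $V$. Lift $Z$ through the chief factors $V$ of $\N(Q)$ in $Q$, one at a time, and correct each lift by a class in $H^1(U,V)$. We get an $\N(Q)$-torsor on $U$ with restrictions $\beta_a$. Replace it inside each $\zeta_a$ by a filling of $\beta_a$, and apply (F7).
\end{proof}

We also need to control a lift on all boundary circles of a region. It is enough to leave one circle free, and only in some directions. Below, $\zeta_0,\dots,\zeta_s$ are the boundary circles of a region $W$, in any order.

\begin{lem}\label{linear}
Let $\pi(W)\to\Gamma$ be a surjection onto a finite group and let $V$ be a finite $\mathbb F_p[\Gamma]$-module. Let $B\subseteq V$ be a $\pi(\zeta_0)$-stable subspace which generates $V$ as a module. Then
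$$H^1(W,V)\longrightarrow H^1(\zeta_0,V/B)\oplus\bigoplus_{j\geq1}H^1(\zeta_j,V)$$
is surjective.
\end{lem}

\begin{proof}
The bundle $\VV$ has a basis $e_1,\dots,e_d$ on an affinoid neighborhood of $W$. Let $\VV_j$ be its space of sections over $\HH(\zeta_j)$, and let $\mathcal B\subseteq\VV_0$ be the subspace defined by $B$. By (F4), it suffices to show that $\VV(W)+\mathcal B$ is dense in $\bigoplus_j\VV_j$. This Banach space is of countable type, so the Hahn--Banach theorem applies. We must show that a continuous functional $(\ell_j)$ which kills $\VV(W)$ and $\mathcal B$ is zero.

On $W^\circ=W\setminus\{\zeta_0,\dots,\zeta_s\}$, define an $\OO$-linear map $\omega:\VV\to\OO$ by
$$\omega(e_i)(z)=\sum_j\ell_j\left(\frac{e_i}{z-x}\right).$$
The same sum vanishes for $z\notin W$. Expand both sums in geometric series near a circle $\zeta_j$ about $a$. On a thin annulus in $W^\circ$ adjacent to $\zeta_j$ we get
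$$\omega(e_i)(z)=\pm\sum_{n\in\mathbb Z}\ell_j\big((x-a)^ne_i\big)(z-a)^{-n-1}.$$
Thus $\ell_j(f)=\pm\operatorname{Res}\omega(f)\,dz$ for every section $f$ defined near $\zeta_j$. Apply this to $(x-a)^nf$ for all $n$, where $f$ is a section of $B\otimes\OO$ near $\zeta_0$. It follows that $\omega$ kills $B\otimes\OO$ on an annulus adjacent to $\zeta_0$.

The $\Gamma$-torsor $Y^\circ$ over $W^\circ$ is connected, and $\omega$ corresponds to a $\Gamma$-equivariant map $V\to\OO(Y^\circ)$. The image of an element of $B$ vanishes on an annulus, hence everywhere. The kernel is a submodule containing $B$, so $\omega=0$. Therefore all $\ell_j$ vanish.
\end{proof}

If the image of $\beta:\pi(\zeta)\to M$ normalizes $B\leq M$, we write $\beta'\equiv\beta \bmod B$ when $\beta'(\sigma)\in\beta(\sigma)B$ for all $\sigma$. We note the following.

\begin{itemize}
\item[$(*)$] Let $V\unlhd M$ be a $p$-group and let $\nu:\pi(\zeta)\to M/V$ be congruent to $\beta$ modulo $BV/V$. Then $\nu$ has a lift $\beta'\equiv\beta\bmod B$.
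\end{itemize}
Indeed, the elements of $\beta(\sigma)B$ above $\nu(\sigma)$ form a coset of $B\cap V$. These cosets define a homomorphism to $(B\cdot\im\beta)/(B\cap V)$, which lifts by (F4).

\begin{prop}\label{runge}
Let $A$ be a normal $p$-subgroup of a finite group $M$. Let $\alpha:\pi(W)\to M/A$ be surjective, and let $\beta_j:\pi(\zeta_j)\to M$ lift the restrictions of $\alpha$. Suppose that $B\leq A$ is normalized by $\im\beta_0$ and has normal closure $A$ in $M$. Then $\alpha$ has a lift $\rho:\pi(W)\to M$ whose restrictions are $A$-conjugate to $\beta_j$ for $j\geq1$, and to some $\beta_0'\equiv\beta_0\bmod B$ for $j=0$. If $B=A$, then $\alpha$ need not be surjective.
\end{prop}

\begin{proof}
We use induction on $|A|$, and may assume that $A\neq1$.

(1) Suppose that $B\unlhd A$. The elements of order dividing $p$ in $B\cap\mathbf Z(A)$ form a nontrivial group $B_0$. Its normal closure $V$ in $M$ is an $\mathbb F_p[M/A]$-module. By induction there is a solution $\bar\rho$ for $M/V$ and $BV/V$. Conjugate the $\beta_j$ by elements of $A$, which does not change $B$, and apply $(*)$ to $\beta_0$. We may then assume that every $\beta_j$ lifts the restriction of $\bar\rho$.

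Take any lift of $\bar\rho$ to $M$. On $\zeta_j$ it differs from $\beta_j$ by a cocycle with values in $V$. By \autoref{linear}, we can twist the lift so that these cocycles become coboundaries for $j\geq1$, and a coboundary modulo $B_0$ for $j=0$. This gives $\rho$. If $B=A$, then $B_0=V$, and we can apply \autoref{linear} with $\Gamma=\im\alpha$.

(2) Suppose that $B$ is not normal in $A$. Its normal closure $A_1$ in $A$ is a proper subgroup, and is also its normal closure in $M'=A\cdot\im\beta_0$. Cut $W$ along a circle $\zeta'$ close to $\zeta_0$, into an annulus $W_0$ bounded by $\zeta_0,\zeta'$ and a region $W_1$. If $W_0$ is thin enough, then $\alpha$ has image $M'/A$ on $W_0$ and is still surjective on $W_1$.

There is a surjective lift $\alpha':\pi(W_0)\to M'/A_1$ of $\alpha$ which restricts to $\beta_0\bmod A_1$. To see this, remove from $W_0$ a small disc on which $\alpha$ is trivial. On its boundary prescribe the restriction of a connected $A/A_1$-torsor on the disc, which exists by (F2). Apply the case $B=A$ with $\zeta'$ as the free circle, and glue the disc back.

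Lift $\alpha'|_{\zeta'}$ to $\beta':\pi(\zeta')\to M'$. Apply (1) to $W_1$, with the subgroup $A_1$ and the homomorphism $\beta'$ at $\zeta'$. We get a lift on $W_1$ whose restriction $\beta''$ to $\zeta'$ still lifts $\alpha'|_{\zeta'}$. Now apply the induction hypothesis to $W_0$, $\alpha'$ and $B\leq A_1\unlhd M'$, prescribing $\beta''$ on $\zeta'$. The two lifts glue to give $\rho$.
\end{proof}

\section{Wild inertia on the Berkovich line}\label{berk}

Let $Y$ be a $G$-torsor on $\Aff_\Omega\setminus\Sigma$, in either characteristic. For $\xi=\zeta(a,r)$, let $\D_\xi$ be the closed disc bounded by $\xi$. Its points are said to lie \emph{below} $\xi$.

By simultaneous semistable reduction \cite[Theorem A]{ABBR}, there is a finite tree $\T$ in the analytic projective line, containing $\Sigma\cup\{\infty\}$ and any given finite set of points of type $2$, whose preimage is a skeleton of the cover. So the annuli over its open edges are covered by annuli, where punctured discs count as annuli, and the discs in its complement are covered by discs. By a \emph{vertex} we mean a vertex of $\T$ of type $2$. We recall the resulting local description. All groups in it are defined up to conjugacy.

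Let $\xi$ have type $2$ and let $\eta$ be a point over it. The stabilizer $G_\xi$ of $\eta$ is the monodromy group of $Y$ near $\xi$. The kernel $R_\xi$ of its action on the residue curve at $\eta$ is a $p$-group. The separable part of the residue extension is a connected $G_\xi/R_\xi$-torsor $Y_\xi$ on an open subset of $\Aff_k$.

The branches $v$ at $\xi$ correspond to the points of $\Proj_k$, the upward branch corresponding to $\infty$. Let $I_v\leq G_\xi$ be the preimage of the inertia group of $Y_\xi$ at $v$, and let $Q_v$ be its Sylow $p$-subgroup. On a thin annulus in the branch $v$, the torsor $Y$ has monodromy group $I_v$. It has a type $(Q_v,c)$ there, which reduces to the type of $Y_\xi$ at $v$. For $\xi'$ on the skeleton of this annulus, $R_{\xi'}=Q_v$; we take this as the definition if $\xi'$ is a circle. The group and the type are constant along each open edge. If the edge ends in $\Sigma\cup\{\infty\}$, they are the inertia group and the type at that end.

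If $v$ points into a disc of the complement of $\T$, then $I_v$ is the monodromy group on the whole disc. It is a $p$-group, since an automorphism of an open disc of order prime to $p$ has a fixed point.

We call $\xi$ \emph{wild} if $R_\xi\neq1$, and an edge wild if its interior points are. To measure this, extend scalars so that there is a rational point $b$ over $\xi=\zeta(a,r)$. The monodromy group of $Y$ on the open disc of radius $r$ about $b$ is $R_\xi$.

\begin{dfn}
For a strongly closed set $X$, let $\delta_X(\xi)$ be the least $d\geq0$ such that the monodromy group on the open disc of radius $r\exp(-d)$ about $b$ is contained in $X$. We write $\delta=\delta_{\{1\}}$.
\end{dfn}

Thus $\delta_X(\xi)=0$ if and only if $R_\xi\subseteq X$. Slopes are always taken with respect to $\log r$. For $X=\{1\}$, the next two lemmas belong to the known theory of Herbrand functions and radii of convergence \cite{Tem,Bal,BP}. We prove the relative versions that we need.

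\begin{lem}\label{herbrand}
\begin{enumerate}[label={\upshape(\alph*)}]
\item The function $\delta_X$ is continuous and piecewise affine along paths. After a finite subdivision of $\T$, it is affine on every edge. If $\Omega=\Omega_0$, it is constant on the edges which end in $\Sigma\cup\{\infty\}$.
\item Let $\xi$ be a vertex with $\delta_X(\xi)=0$. Then $Y_\xi$ is $X$-small if and only if the slope of $\delta_X$ just above $\xi$ lies strictly between $0$ and $1$.
\item Consider the constant torsor defined by a torsor over $k((1/x))$ with largest upper break $\sigma$. It has $\delta(\zeta(0,r))=\sigma\log r$ for $r>1$. If $b$ lies in a complete extension of $\Omega_p$ and $|b|>1$, the torsor is geometrically trivial on the disc $|x-b|<|b|^{1-\sigma}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be a coordinate on an annulus over an edge, or over a thin annulus in a branch at $\xi$, and let $I$ be its stabilizer. In the second case we choose $w$ to be defined near $\eta$ and to reduce to a uniformizer at the branch, so that what follows also holds at $\eta$. For $\eta'$ on the skeleton, over $\xi'=\zeta(a,r)$, put
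$$i(s)=\log|w(\eta')|-\log|(sw-w)(\eta')|\qquad(s\in I).$$
After extending scalars, take a rational point $b'$ over $\eta'$, with image $b$. For $j\geq0$, the disc $|w-w(b')|<|w(b')|\exp(-j)$ about $b'$ has stabilizer $\{s:i(s)>j\}$. The zeros of $x-b$ on the disc with $j=0$ are the points $s(b')$ with $i(s)>0$. So the image of the disc with parameter $j$ has radius $r\exp(-\sum_s\min(i(s),j))$. Hence
\begin{equation}\label{formula}
\delta_X(\xi')=\sum_{s\in I}\min(i(s),j_X),\qquad j_X=\max\big(\{0\}\cup\{i(s):s\in I\setminus X\}\big).
\end{equation}

For $s\neq1$, the function $i(s)$ is continuous and piecewise affine, with finitely many breaks, all of type $2$. In characteristic $0$, near a point over $\Sigma\cup\{\infty\}$, we can choose $w$ so that $sw/w$ is constant. This proves (a).

In (b), let $J=I/R_\xi$ be the inertia group of $Y_\xi$ at $\infty$, and let $r_0$ be the radius of $\xi$. Just above $\xi$, the numbers $i(s)$ with $s\in R_\xi$ are bounded away from $0$. For $s\notin R_\xi$ we have $i(s)=\bar\imath(s)\log(r/r_0)/|I|$, where $\bar\imath(s)$ is the lower ramification number of the image of $s$ in $J$. So \eqref{formula} is the usual formula for the Herbrand function of $J$. It shows that the slope is the largest $u$ for which the preimage of $J^u$ is not contained in $X$, or $0$ if there is no such $u$. This proves (b). For a constant torsor the same formula for $i(s)$ holds for all $r>1$ and at every point $b'$, which gives (c).
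\end{proof}

From now on, $\T$ is subdivided as in (a).

\begin{lem}\label{convex}
\begin{enumerate}[label={\upshape(\alph*)}]
\item On the skeleton of an open annulus disjoint from $\Sigma$, the function $\delta$ is convex.
\item If an open disc is disjoint from $\Sigma$ and its boundary point is not wild, then $Y$ is trivial on the disc.
\item If $\xi\in\T$ and $\delta_X(\xi)=0$, then $\delta_X$ vanishes on each disc of the complement of $\T$ attached at $\xi$.
\item Let $\xi$ be a vertex with $\delta_X(\xi)>0$. Let $s$ be the slope of $\delta_X$ on the edge above $\xi$, and let $s_i$ be its slopes on the edges directly below $\xi$. Then $s-1\geq\sum_i(s_i-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider any torsor on a connected strictly affinoid subdomain of the line, and choose a basis of its algebra of functions. The divided derivatives $\partial^{[n]}$ with respect to $x$ extend to this algebra. Let $M_n$ be the matrix expressing $\partial^{[n]}$ of the basis in terms of the basis, and put
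$$F(\xi)=\limsup_{n}\tfrac1n\log\|M_n(\xi)\|.$$
The torsor is trivial on an open disc exactly when all Taylor series of the basis at the center converge on it. So $\delta=\max(0,F+\log r)$ for this torsor.

The function $F$ inherits three properties from the functions $\log\|M_n\|$. It is convex on the skeleton of an annulus. It is nondecreasing along upward paths in a disc. If the $t_i$ are rational and the $a_i$ lie outside an affinoid subdomain, then $F-\sum t_i\log|x-a_i|$ attains its maximum on the subdomain at a boundary point.

The first property gives (a). In (b), the second gives $\delta=0$ on the disc. So $F(a)\leq F(\zeta(a,r))\leq-\log r$ on every closed subdisc, and the Taylor series at $a$ converge on the whole disc.

On a disc in the complement of $\T$, the monodromy group $I_v$ is a $p$-group. So $\delta_X$ is the function $\delta$ of the quotient torsor with group $I_v/(I_v\cap X)$. Hence it has slope at least $1$ wherever it is positive on this disc. This proves (c).

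For (d), take $F$ for the $G_\xi/(R_\xi\cap X)$-torsor on an affinoid neighborhood of $\xi$. Near $\xi$ in any branch, the maximum defining $j_X$ is attained in $R_\xi\setminus X$. So \eqref{formula} shows that $\delta_X=F+\log r$ there. Enlarge the list of downward branches to a nonempty finite list containing all those whose discs do not lie in the neighborhood. The added slopes are at least $1$, so it suffices to prove the inequality for the longer list.

If it fails, choose rational $t_i<s_i-1$ with $\sum t_i>s-1$, and a point $a_i$ in the $i$th branch. Then $F-\sum t_i\log|x-a_i|$ decreases strictly as we leave $\xi$ upward or along a listed branch. This contradicts the third property on a small affinoid neighborhood of $\xi$.
\end{proof}

\begin{prop}\label{small}
Let $\Omega=\Omega_0$. Suppose that the $p$-parts of the branch cycles at $\Sigma$ lie in $X$, and that $\delta_X$ is not identically zero. Then there is a vertex $\xi$ such that $\delta_X=0$ on $\D_\xi$ and $Y_\xi$ is $X$-small.
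\end{prop}

\begin{proof}
Suppose not. Call an edge \emph{active} if $\delta_X$ is nonzero somewhere on it or on the part of $\T$ below it. The edges ending in $\Sigma$ are not active. We show by upward induction that every active edge has slope at least $1$. Let $\xi$ be its lower end.

If $\delta_X(\xi)>0$, then all edges directly below $\xi$ are active, and we apply \autoref{convex}(d). If $\delta_X(\xi)=0$, then none of them is active, since $\delta_X\geq0$ cannot have positive slope just below $\xi$. So $\delta_X=0$ on $\D_\xi$ by \autoref{convex}(c). The slope above $\xi$ is positive, and it is at least $1$ by \autoref{herbrand}(b) and our assumption.

By \autoref{convex}(c), the edge ending at $\infty$ is active. But its slope is $0$ by \autoref{herbrand}(a).
\end{proof}

We call $\{\zeta(0,r):r\geq1\}$ the \emph{ray}, and we take $\zeta(0,1)$ to be a vertex.

\begin{lem}\label{equidistant}
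Let $\Omega=\Omega_0$. Suppose that the points of $\Sigma$ are integral with distinct reductions, and that some branch cycle at $\Sigma$ has order divisible by $p$. Let $g$ be the branch cycle at $\infty$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If a vertex $\xi$ off the ray is not wild, then $Y_\xi$ has at most one branch point in $\Aff_k$. There it is tame, and its type is a branch cycle at $\Sigma$.
\item If $p$ divides the order of $g$, then the whole ray is wild.
\item Otherwise, let $\xi$ be the lowest point of the ray which is not wild. Then $\xi$ is a vertex different from $\zeta(0,1)$, and $Y_\xi$ is a torsor on $\Gm$ which is wild at $0$ and has type $g$ at $\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
On the path from $a\in\Sigma$ to $\zeta(0,1)$, the function $\delta$ is convex and is constant near $a$, so it is nondecreasing. In particular $\zeta(0,1)$ is wild. Similarly, $\delta$ is nonincreasing on the ray. This proves (b).

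By \autoref{convex}(b), if $\xi$ is not wild then $Y_\xi$ is unramified at every downward branch which misses $\Sigma$. In (a), the disc $\D_\xi$ contains at most one $a\in\Sigma$, and the path from $a$ to $\xi$ has no wild point. In (c), the path from $\xi$ to $\infty$ has no wild point. At each interior vertex of these paths, the residual torsor is a tame torsor on $\Gm$, hence a Kummer torsor. So the type is constant along them. Finally, the edge of the ray below $\xi$ in (c) is wild.
\end{proof}

\begin{crl}\label{primitive}
Let $H$ be a finite group of order divisible by $p$, and let $c\in H$ be a $p'$-element. There is an $H$-torsor on $\mathbb G_{m,k}$ which is wild at $0$ and has type $c$ at $\infty$. There is also one which has type $c$ at $0$ and is wild at $\infty$.
\end{crl}

\begin{proof}
Take $u\in H$ of order $p$, and apply \autoref{equidistant}(c) to the branch cycles $u$ and $u^{-1}c$ at $0$ and $1$. For the second torsor, do this for $c^{-1}$ and replace $x$ by $1/x$.
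\end{proof}

In characteristic $p$, we can make a whole path wild by changing the valuation.

\begin{lem}\label{inversion}
Let $Y_1,Y_2$ be $G$-torsors on $\mathbb G_{m,k}$. Suppose that $Y_1$ is wild at $0$ and has type $c$ at $\infty$, while $Y_2$ has type $c$ at $0$ and is wild at $\infty$. Then there is a $G$-torsor on $\Gm$ over $\Omega_p$ which has the inertia group and type of $Y_1$ at $0$ and of $Y_2$ at $\infty$, and for which every point $\zeta(0,r)$ is wild.
\end{lem}

\begin{proof}
On $1<|x|<|t|^{-1}$, both $Y_1$ and the pullback of $Y_2$ by $x\mapsto tx$ are the Kummer torsor of type $c$. They glue to an algebraic torsor on $\Gm$. Conjugate it by an automorphism of the abstract field $\Omega_p$ which fixes $k$ and sends $t$ to $t^{-1}$. The new torsor agrees formally with $Y_1$ at $0$, and with the pullback of $Y_2$ by $x\mapsto x/t$ at $\infty$. These isomorphisms hold on small punctured discs, since the field of convergent Laurent series is henselian.

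By \autoref{herbrand}(c), there are $\sigma_1,\sigma_2>0$ such that $\delta(\zeta(0,r))$ equals $\sigma_1\log(1/r)$ for small $r$ and $\sigma_2\log(r/|t|)$ for large $r$. By convexity it is at least the maximum of these two functions for all $r$. The first is positive for $r<1$ and the second for $r>|t|$.
\end{proof}

\section{Realizable types in Sylow normalizers}

We first observe that the $p$-subgroup in a realizable type can be enlarged.

\begin{lem}\label{up}
Let $(Q,c)$ be realizable. Let $H\geq Q$ be a subgroup which is generated by $p$-elements and normalized by $c$. Then $(S,c')$ is realizable for some Sylow $p$-subgroup $S$ of $H$ and some $c'\in cH$.
\end{lem}

\begin{proof}
If $Q$ is not Sylow in $H$, then $p$ divides the order of $\N_{H\langle c\rangle}(Q)/Q$. By \autoref{primitive}, this group has a torsor on $\Gm$ which has type $cQ$ at $0$ and is wild at $\infty$. By \autoref{assembly}, a type $(Q',c')$ with $Q<Q'\leq H$ is realizable. The induced torsor under the cyclic $p'$-group $H\langle c\rangle/H$ is a Kummer torsor, so $c'\in cH$. Now repeat.
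\end{proof}

In the next theorem $K$ is allowed to be empty, which is needed for the induction.

\begin{thm}\label{sylow}
Let $X$ be a strongly closed set such that $K\cup X$ generates $G$. Suppose that no $K$-cover of $\Aff_k$ is $X$-small. Then $X$ contains every $p$-element of $G$, and $(S,c)$ is realizable for every Sylow $p$-subgroup $S$ and every $c\in\N(S)$.
\end{thm}

\begin{proof}
We use induction on $|G|$.

(1) Let $T$ be a maximal $X$-subgroup, so that $X\cap\N(T)=T$. Let $\Lambda(T)$ be the set of $c$ such that $(T,c)$ is a realizable type. It contains $T$ and is invariant under conjugation by $\N(T)$. We claim that it is closed under products. It is then a normal subgroup of $\N(T)$, and $\Lambda(T)/T$ is a $p'$-group.

Let $a,b\in\Lambda(T)$. Over $\Omega_0$, take an $\N(T)/T$-torsor $Y$ with branch cycles $aT$, $bT$, $abT$ at $0$, $1$, $\infty$. Consider the edges with no wild point on or below them. Each has its type in $\Lambda(T)/T$, by upward induction and \autoref{assembly} applied to the residual torsors. If $Y$ has no wild point, the top edge gives $ab\in\Lambda(T)$.

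Otherwise, apply \autoref{small} to $Y$ and the set $\{1\}$. We get a vertex $\xi$ such that $Y_\xi$ is $\{1\}$-small and all its types on $\Aff_k$ lie in $\Lambda(T)/T$. Then \autoref{assembly} gives an $X$-small $K$-cover, a contradiction. This proves the claim.

If $T=1$, then $\Lambda(T)\supseteq K$ is all of $G$ and we are done. So we assume that $T\neq1$.

(2) Suppose that an $X$-subgroup $Q\neq1$ is normal in $G$. Then $X$ is a union of cosets of $Q$, and its image is strongly closed in $G/Q$. Let $\bar K$ be the image of $K$. By \autoref{assembly}, every $\bar K$-cover of $\Aff_k$ gives a $K$-cover with the same type and ramification groups at $\infty$ modulo $Q$. So the hypotheses pass to $G/Q$, and the conclusions pass back to $G$.

We may therefore assume that $O(Q):=\langle X\cap\N(Q)\rangle$ is a proper subgroup for every $X$-subgroup $Q\neq1$. The theorem then holds for $O(Q)$, with the sets $\emptyset$ and $X\cap O(Q)$.

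(3) We define $\Lambda(Q)\unlhd\N(Q)$ for all $X$-subgroups $Q\neq1$, by downward induction on $|Q|$. For maximal $Q$ we use (1). Otherwise choose a maximal $X$-subgroup $Q^+$ of $\N(Q)$. It contains $Q$ properly, and we put
$$\Lambda(Q)=O(Q)\big(\Lambda(Q^+)\cap\N(Q)\big).$$
By the Frattini argument, this is normal in $\N(Q)$ and independent of $Q^+$. The construction is compatible with conjugation in $G$. We prove the following by the same induction.
\begin{enumerate}[label=(\roman*)]
\item The set of $p$-elements of $\Lambda(Q)$ is $X\cap\N(Q)$.
\item If $(Q,c)$ is realizable, then $c\in\Lambda(Q)$.
\item If $Q\leq Q'$ are $X$-subgroups, then $\Lambda(Q)\cap\N(Q')=\Lambda(Q')\cap\N(Q)$.
\end{enumerate}
All three are clear for maximal $Q$, so let $Q$ be nonmaximal. The $p$-elements of $\Lambda(Q^+)\cap\N(Q)$ lie in $O(Q)$, so $\Lambda(Q)/O(Q)$ is a $p'$-group. The $p$-elements of $O(Q)$ lie in $X$ by (2). This proves (i), and shows that $Q^+$ is Sylow in $O(Q)$. Statement (ii) follows from \autoref{up} with $H=O(Q)$, and (ii) for $Q^+$.

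For (iii), we may assume that $Q<Q'$. The group $Q_1=\N_{Q'}(Q)$ is larger than $Q$ and is normalized by $\N(Q)\cap\N(Q')$. Since (iii) holds for $Q_1\leq Q'$, it suffices to treat the case $Q\lhd Q'$. Here we use a second downward induction, on $|Q'|$.

If $Q'$ is maximal in $\N(Q)$, take $Q^+=Q'$. By (2) and (ii) we have $O(Q)\cap\N(Q^+)\leq\Lambda(Q^+)$, and (iii) follows from the definition. Otherwise let $Q''>Q'$ be a maximal $X$-subgroup of $H=\N(Q)\cap\N(Q')$. Then $H=\langle X\cap H\rangle\N_H(Q'')$. The first factor lies in both $\Lambda(Q)$ and $\Lambda(Q')$. By the two induction hypotheses, each of these groups meets the second factor in $\Lambda(Q'')\cap H$. This proves (iii).

(4) Let $Y$ be a $G$-torsor as in Section~\ref{berk}, in either characteristic. Call an edge \emph{null} if the Sylow $p$-subgroup $Q$ of its group $I$ is a nontrivial $X$-subgroup and $I\leq\Lambda(Q)$. Let $\xi$ be a wild vertex with $\delta_X=0$ on $\D_\xi$. Assume the following.
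\begin{itemize}
\item[$(\dagger)$] Each wild edge in $\D_\xi$ ending in $\Sigma$ is null. For each vertex $\xi'\in\D_\xi$ which is not wild, $Y_{\xi'}$ is a $K$-cover of $\Aff_k$.
\end{itemize}
We claim that $Y_\xi$ is not $X$-small, and that the edge above $\xi$ is null if $\delta_X$ vanishes on it.

We argue by upward induction. An edge directly below $\xi$ is wild. It is null by $(\dagger)$ if its lower end is in $\Sigma$, by $(\dagger)$ and (ii) if its lower end is not wild, and by induction otherwise. So its group lies in $\Lambda(R_\xi)$ by (iii). For any other downward branch $v$, the group $I_v$ is an $X$-subgroup, and it lies in $\Lambda(R_\xi)$ by (i).

Hence the quotient of $Y_\xi$ with group $G_\xi/(G_\xi\cap\Lambda(R_\xi))$ is unramified on $\Aff_k$. Suppose that $Y_\xi$ is $X$-small, or that $\delta_X$ vanishes on the edge above $\xi$. Then $I(\infty)^1$ acts trivially on this quotient, so $G_\xi\leq\Lambda(R_\xi)$ by (F3). The first case now contradicts (i). In the second case the edge is null by (iii).

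(5) Write a given $g\in G$ as a product of nontrivial elements of $K\cup X$, at least one of which lies in $X$. Let $Y$ be a torsor over $\Omega_0$ with these branch cycles at integral points with distinct reductions. The group of a wild edge ending in $\Sigma$ is generated by an element of $X$, so such an edge is null. By \autoref{equidistant}(a), the residual torsor at any vertex off the ray which is not wild is a $K$-cover of $\Aff_k$.

Suppose that $g$ is a $p$-element outside $X$. Then $\delta_X>0$ near $\infty$, and the ray is wild. Take $\xi$ as in \autoref{small}. If $\xi$ is not wild, then $Y_\xi$ is an $X$-small $K$-cover, contrary to hypothesis. If $\xi$ is wild, we contradict (4). So $X$ contains all $p$-elements. In particular $\delta_X=0$ for every torsor, and $S=T$ is a Sylow subgroup.

(6) It remains to show that every $p'$-element $c\in\N(S)$ lies in $\Lambda(S)$. Take $g=c$ in (5), and let $Y_1$ be the residual torsor of \autoref{equidistant}(c). Its inertia group at $0$ is the group of an edge of the ray, and this edge is null by (4).

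Let $V$ be the group of elements of order dividing $p$ in $\mathbf Z(S)$, and let $n$ be the order of $c$. The Kummer torsor of type $c$ makes $V$ a local system on $\mathbb G_{m,k}$. The bundle $\VV$ has a nonzero section $vx^{j/n}$, with $v\in V\otimes k$ an eigenvector of $c$ and $j>0$ prime to $p$. Twist the Kummer torsor by the class of this section. The result $Y_2$ has type $c$ at $0$. At $\infty$ it has type $(Q,c)$, where $1\neq Q\leq V$ is its wild inertia group.

Apply \autoref{inversion} to $Y_1$ and $Y_2$. The resulting torsor satisfies $(\dagger)$. Indeed, its edge at $0$ is null, and a vertex which is not wild does not lie above $0$, so \autoref{convex}(b) applies to it. By (4), the edge at $\infty$ is null. Therefore $c\in\Lambda(Q)\cap\N(S)\leq\Lambda(S)$, by (i) and (iii).
\end{proof}

\section{Removal of the wild ramification}

From now on we assume that $K$ generates $G$, and we work over $\Omega_p$. Let $S$ be a Sylow $p$-subgroup of $G$ and let $M=\N(S)$. By \autoref{sylow} for the set of all $p$-elements, every type $(S,c)$ is realizable.

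\begin{prop}\label{absorber}
Let $T<S$ be a normal subgroup of $M$. There are subgroups $A\unlhd J\leq S$ with $A\not\leq T$, a circle $\zeta$, and a homomorphism $\mu:\pi(\zeta)\to J$ with the following property. For every $\mu'\equiv\mu\bmod A$, there is a fillable $\mu''\equiv\mu'\bmod A\cap T$.
\end{prop}

\begin{proof}
Let $\zeta=\zeta(0,r)$ be any circle with $r>1$.

(1) Suppose that some element of $T$ is $G$-conjugate to an element of $S\setminus T$. Alperin's fusion theorem \cite{Alp} writes this conjugation as a sequence of steps, followed by conjugation by an element of $M$. Each step conjugates an element of some $Q\leq S$ by a $p$-element of $\N(Q)$, where $\N_S(Q)$ is Sylow in $\N(Q)$. So for one such $Q$, the group $H$ generated by the $p$-elements of $\N(Q)$ does not normalize $T\cap Q$.

Let $J=\N_S(Q)$, and let $A\leq Q$ be the normal closure of $T\cap Q$ in $H$. Then $A\not\leq T$ and $A\cap T=Q\cap T$. By (F2), there is a connected $H$-torsor on $\D_\zeta$ whose restriction $\mu$ to $\zeta$ takes values in $J$. Apply \autoref{runge} to its quotient with group $H/A$, with $\beta_0=\mu'$ and $B=A\cap T$. This gives $\mu''$.

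(2) Otherwise the union $X$ of the conjugates of $T$ is strongly closed, and $X\cap S=T\neq S$. By \autoref{sylow}, there is an $X$-small $K$-cover $E$ of $\Aff_k$. Let $I$ be its inertia group at a point over $\infty$, chosen so that the wild inertia group $Q$ lies in $S$. Then $Q_0=Q\cap T=Q\cap X$ is normal in $I$ and proper in $Q$. Let $\bar E$ be the constant $I/Q_0$-torsor on $\{|x|>1\}$ defined by $E$. Its largest upper break $\sigma$ is less than $1$.

We take $A=J=Q$ and $\mu=1$. Given $\mu':\pi(\zeta)\to Q$, let $\bar\mu$ be its reduction modulo $Q_0$. We will find a polynomial $f$ such that $f^*\bar E$ restricts to $\bar\mu$ on $\zeta$.

Let $L=\HH(\zeta)$. The group $I/Q_0$ acts on the smooth compactification of $E/Q_0$ and fixes a point over $\infty$. Twist this curve by $\bar\mu$. We get a smooth curve over $L$ on which that point is rational. In a local parameter $u$ there, the map to the line is a Laurent series
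$$\Phi(u)=\sum_{j\geq-n}c_ju^j,\qquad c_j\in L,\quad c_{-n}\neq0,\quad n\geq1,$$
which converges for small $u\neq0$. Every small $u\in L^\times$ gives a rational point of the twist. So the fiber of $\bar E$ over $\Phi(u)\in L$ is isomorphic to $\bar\mu$.

Choose $C\geq1$ and then $R$ large, so that for $0<|u|\leq1/R$ the above applies and
$$\Big|\sum_{j\geq0}c_ju^j\Big|\leq C<|\Phi(u)|^{1-\sigma}.$$
This is possible because $\sigma<1$. Take $u=(\lambda x^N)^{-1}$, where $\lambda\in\Omega_p$ satisfies $R\leq|\lambda|r^N\leq2R$. For $1\leq j\leq n$, write $c_{-j}=\sum_ic_{j,i}x^i$. The part of negative degree of $c_{-j}u^{-j}$ has norm at most
$$(2R)^j\max_{i<-Nj}|c_{j,i}|r^i,$$
which tends to $0$ as $N\to\infty$. So for large $N$ there is $f\in\Omega_p[x]$ with $|f-\Phi(u)|\leq C$ in $L$. After adding a small general linear polynomial, we may assume that $f$ is \'etale over the finite branch points of $E$.

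By \autoref{herbrand}(c), the torsor $\bar E$ is geometrically trivial on a disc over $L$ containing both $f$ and $\Phi(u)$. On this disc it is therefore pulled back from $L$, and its fibers at these two points are isomorphic. Now $f^*E$ is a $K$-cover of the line. Its restriction to $\zeta$ takes values in $I$ and, after conjugation in $I$, reduces to $\bar\mu$ modulo $Q_0$. This restriction is the required $\mu''$.
\end{proof}

\begin{thm}\label{fill}
If $K$ generates $G$, then every homomorphism $\beta:\pi(\zeta)\to G$ is fillable.
\end{thm}

\begin{proof}
After an affine change of coordinate, $\zeta=\zeta(0,r)$ with $r>1$.

(1) First suppose that $\beta$ takes values in $S$. Put $T_0=1$. If $T_i\neq S$, apply \autoref{absorber} to $T_i$ to get $A_i$ and $\mu_i$, and let $T_{i+1}$ be the normal closure of $T_iA_i$ in $M$. We reach $T_d=S$ for some $d$.

By (F1), there is a connected $M/S$-cover of $\Proj_k$ which is unramified at $\infty$. Form a region $W$ by removing from $\D_\zeta$ small discs about finitely many points of $k$. We attach $\beta$ to $\zeta$, and we choose the discs and attach homomorphisms to their boundaries as follows.
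\begin{itemize}
\item About each branch point, of type $cS$ say, a fillable homomorphism of type $(S,c)$.
\item About one further point, a fillable surjection onto $S$. It exists by (F2), since a connected $S$-torsor on $\Aff_k$ is totally ramified at $\infty$.
\item About $d$ further points, affine copies of $\mu_0,\dots,\mu_{d-1}$, on circles $\zeta_0,\dots,\zeta_{d-1}$.
\end{itemize}
The cover defines a surjection $\alpha_d:\pi(W)\to M/T_d$. On each boundary circle it agrees, up to conjugacy, with the attached homomorphism modulo $T_d$.

Suppose that $\alpha_{i+1}:\pi(W)\to M/T_{i+1}$ is a lift of $\alpha_d$ which agrees with the attached homomorphisms in this sense. It is surjective because of the second item. Apply \autoref{runge} to the groups
$$A_iT_i/T_i\leq T_{i+1}/T_i\unlhd M/T_i,$$
with $\zeta_i$ as the free circle. We get a lift $\alpha_i$ which agrees with the attached homomorphisms on all other circles. By $(*)$, its restriction to $\zeta_i$ is conjugate to the reduction of some $\mu'\equiv\mu_i\bmod A_i$. By \autoref{absorber}, there is a fillable $\mu''$ with the same reduction modulo $T_i$. We attach $\mu''$ to $\zeta_i$ in place of $\mu_i$. The later steps do not change it.

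In the end we have $\alpha_0:\pi(W)\to M$, which is conjugate to $\beta$ on $\zeta$ and is fillable on every other boundary circle. So $\beta$ is fillable.

(2) Next suppose that $\beta$ has a realizable type $(Q,c)$. Remove from $\D_\zeta$ small discs about $0$ and $1$. On the boundary of the first, prescribe a fillable homomorphism of type $(Q,c)$. Apply \autoref{runge} to the Kummer torsor with group $Q\langle c\rangle/Q$, with $B=A=Q$ and with the circle about $1$ free. We get a torsor which restricts to $\beta$ on $\zeta$, is fillable about $0$, and takes values in $Q$ on the circle about $1$. By (1) it is fillable there too. So $\beta$ is fillable.

(3) It remains to show that every type $(Q,c)$ is realizable. We use downward induction on $|Q|$, the Sylow case being known. If $Q$ is not Sylow, then $p$ divides $|\N(Q)/Q|$. By \autoref{primitive}, there is an $\N(Q)/Q$-torsor $Z$ on $\mathbb G_{m,k}$ which is wild at $0$ and has type $cQ$ at $\infty$. Lift its restriction to a small circle about $0$ to $\N(Q)$. The lift has a type $(Q',c')$ with $Q'>Q$, so it is fillable by induction and (2). By \autoref{assembly}, $(Q,c)$ is realizable.
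\end{proof}

\section{Determination of the tuples which occur}

Let $K$ be the union of distinct nontrivial classes $K_1,\dots,K_m$ of $p'$-elements, and continue to assume that $K$ generates $G$. Let $h$ be the least common multiple of the orders of the elements of $K$. Let $C$ be a smooth connected projective curve over $k$.

We will use the following standard operation. Let $Y$ be a $G$-cover of $C$, and let $Y'$ be a $K$-cover of $\Proj_k$ unramified at $\infty$. Over $\Omega_p$, the cover $Y$ is trivial on the residue disc of any unramified point, and $Y'$ is trivial on $\{|x|>1\}$. So we can \emph{insert} a rescaled copy of $Y'$ in that residue disc and then specialize to $k$. This keeps the completions of $Y$ at any given finite set of other points, and adds the branch points of $Y'$. By a choice of gluing, the new monodromy group contains that of $Y$ and any given conjugate of that of $Y'$. In particular, for $g\in K$ we can insert the cyclic cover with $h$ branch points of type $g$.

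\begin{prop}\label{grunwald}
Let $x_1,\dots,x_s\in C(k)$ be distinct, and let $E_j$ be a $G$-torsor over the completion of $k(C)$ at $x_j$. There is a connected $K$-cover of $C\setminus\{x_1,\dots,x_s\}$ whose completion at each $x_j$ is $E_j$.
\end{prop}

\begin{proof}
A local parameter $z$ at $x_j$ identifies the residue disc of $x_j$ over $\Omega_p$ with $\{|z|<1\}$. Choose $r<r'<1$ outside $|\Omega_p^\times|$. On $\{0<|z|\leq r\}$ we take the constant torsor defined by $E_j$. We extend it to a $K$-cover of the annulus $r\leq|z|\leq r'$ which is trivial on $|z|=r'$.

Use the coordinate $x=1/z$, so that the given torsor lies on the outer boundary. Let $(Q,c)$ be its type. Remove from the annulus a small disc about a point $a$. The Kummer torsor in $x-a$ of type $cQ$ is trivial on the inner boundary. By \autoref{runge} with $B=A=Q$ and with the new circle free, it has a lift with the required restrictions to both boundaries. Fill the small disc by \autoref{fill}.

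Now glue these covers to the trivial torsor on the rest of $C$, and apply (F7). Inserting cyclic covers for all $g\in K$ makes the result connected.
\end{proof}

We recall the lifting invariant. Let $U$ be the group generated by symbols $[g]$ for $g\in K$, with relations $[g][g'][g]^{-1}=[gg'g^{-1}]$. The kernel $U_1$ of $U\to G$ is central, so $[U,U]$ is finite by Schur's theorem. Counting symbols in each class gives an isomorphism $\deg:U^{\mathrm{ab}}\to\mathbb Z^m$. We use the Conway--Parker theorem in the form given by Ellenberg, Venkatesh and Westerland and by Wood \cite{Woo}: \emph{there is a constant such that two generating tuples in $K$, with at least this many entries in every $K_i$, lie in the same braid orbit if and only if the products $[g_1]\cdots[g_n]\in U$ agree.}

For $g\in K_i$, the central element $z_i=[g]^h$ depends only on $i$. The group $\bar U=U/\langle z_1,\dots,z_m\rangle$ is finite, with $\bar U^{\mathrm{ab}}=(\mathbb Z/h)^m$, and the map $U\to\bar U\times\mathbb Z^m$ is injective. Let $\bar U_1$ be the image of $U_1$.

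\begin{dfn}
The \emph{lifting invariant} of a Nielsen tuple $(g_1,\dots,g_n)$ in $K$ is the image of $[g_1]\cdots[g_n]$ in the finite abelian group $\bar U_1$.
\end{dfn}

\begin{thm}\label{mainthm}
Let $G$ be a finite group generated by distinct nontrivial conjugacy classes $K_1,\dots,K_m$ of elements of order prime to $p$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item There is an integer $n_0$ such that the following are equivalent for every Nielsen tuple $(g_1,\dots,g_n)$ in $K_1\cup\dots\cup K_m$ with at least $n_0$ entries in each class.
\begin{enumerate}[label={\upshape(\roman*)}]
\item The tuple occurs in characteristic $p$.
\item In every central extension of $G$ by a finite $p$-group, the lifts $\tilde g_i$ of order prime to $p$ satisfy $\tilde g_1\cdots\tilde g_n=1$.
\item The lifting invariant has order prime to $p$.
\end{enumerate}
\item Let $x_1,\dots,x_s$ be distinct points of a smooth connected projective curve $C$ over $k$. Let $E_j$ be any $G$-torsor over the completion of $k(C)$ at $x_j$, of type $(Q_j,c_j)$. Suppose that $n_1,\dots,n_m$ are all sufficiently large in terms of these data. Then there is a connected $G$-cover of $C$ with completions $E_j$, whose other branch points consist of exactly $n_i$ tame points with type in $K_i$ for each $i$, if and only if
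$$c_1\cdots c_s\,K_1^{n_1}\cdots K_m^{n_m}=1\quad\text{in }G^{\mathrm{ab}}.$$
\end{enumerate}
\end{thm}

\begin{proof}
In (a) we take $k=\overline{\mathbb F}_p$, so that $\Omega_0=\mathbb C_p\cong\mathbb C$.

(1) We show that (i) implies (ii). Let $Y$ be a tame cover with the given tuple and branch locus $\Sigma$. Consider first a central extension of $G$ by $\mathbb Z/p$. By (F4), $Y$ lifts to it over $\Proj_k\setminus\Sigma$. At each point of $\Sigma$, the lift differs from the tame local lift by a character with values in $\mathbb Z/p$. By Artin--Schreier theory and partial fractions, these characters come from one global character unramified outside $\Sigma$. So $Y$ has a tame lift.

By repeating this, $Y$ has a tame lift to any central extension by a finite $p$-group. Lift that cover to characteristic $0$. Its branch cycles lie over the $g_i$, have order prime to $p$, and have product $1$. This is (ii).

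To see that (ii) implies (iii), take the quotient of $\bar U$ by the $p'$-part of $\bar U_1$. It is a central extension of $G$ by a $p$-group, in which $\tilde g$ is the image of $[g]$.

(2) We claim that there is $n_0$ with the following property. Let $u\in U_1$ have image $\bar u\in\bar U_1$ of order prime to $p$, and let all coordinates of $\deg u$ be at least $n_0$. Then some Nielsen tuple with $[g_1]\cdots[g_n]=u$ occurs in characteristic $p$.

The symbols $[g]$ form a conjugation-invariant set $[K]$ of $p'$-elements which generates $\bar U$. For each $p'$-element $\bar u\in\bar U_1$, apply \autoref{grunwald} to $\bar U$ and $[K]$. We get a connected tame $\bar U$-cover $Y_{\bar u}$ of $\Proj_k$ with one marked point of type $\bar u^{-1}$, all other branch points having types in $[K]$. We choose the coordinate so that $\infty$ is none of these points. Let $n_0$ exceed the numbers of branch points of these finitely many covers.

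Now let $u$ be as in the claim. The branch cycles of a lift of $Y_{\bar u}$ to characteristic $0$ satisfy $[g_1]\cdots[g_n]=\bar u$ in $\bar U$. So their multiplicities are congruent to $\deg u$ modulo $h$. By inserting cyclic covers, we make the multiplicities equal to $\deg u$. The branch cycles of the new cover again have product $\bar u$ in $\bar U$, so they have product $u$ in $U$. Its quotient by $\bar U_1$ is a connected tame $G$-cover, unramified at the marked point. This proves the claim.

Enlarge $n_0$ so that the Conway--Parker theorem applies. A tuple satisfying (iii) then lies in the braid orbit of a tuple given by the claim. So (iii) implies (i), and (a) is proved.

(3) The group $G^{\mathrm{ab}}$ has order prime to $p$. So the condition in (b) is necessary by Kummer theory, since principal divisors have degree $0$.

Conversely, fix a cover $Y$ as in \autoref{grunwald}, with $n_i'$ further branch points in the class $K_i$. Suppose that $(n_i)$ satisfies the condition and that $d_i=n_i-n_i'\geq n_0$ for all $i$. Then $\prod_iK_i^{d_i}=1$ in $G^{\mathrm{ab}}$. Since $[U,U]$ maps onto $[G,G]$, there is $u\in U_1$ with $\deg u=(d_i)$.

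The $p$-part of $\bar u$ lies in $[\bar U,\bar U]$, because $\bar U^{\mathrm{ab}}$ is a $p'$-group. After multiplying $u$ by an element of $[U,U]\cap U_1$, we may therefore assume that $\bar u$ has order prime to $p$. By (2), there is a $K$-cover of $\Proj_k$ with exactly $d_i$ branch points in each class $K_i$. Inserting it in $Y$ gives the required cover.
\end{proof}

\end{document}
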